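# A congruence relation with supports, and the generic Tate conjecture for Shimura varieties of abelian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xiao and Zhu proved that, for strongly general Satake parameters, the basic locus accounts for the middle-degree Tate classes on certain compact Shimura varieties mod $p$, in situations without endoscopy. They conjectured that this holds for general Shimura varieties. We prove their conjecture for every Shimura variety of abelian type with hyperspecial level at $p>2$, together with semisimplicity of Frobenius on these classes. The result follows from a refinement of the Eichler–Shimura relation, valid for all Satake parameters, which says on which Newton strata each Frobenius eigenspace is supported. This refinement also gives cases of the generalized Tate conjecture, and Hecke-localized forms of the conjectures of Beilinson and Parshin.

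## 1. Introduction

### 1.1 Notation

Let $(G,X)$ be a Shimura datum of abelian type, of dimension $d$. Let $p>2$, and let $K=K_pK^p$ with $K_p$ hyperspecial and $K^p$ sufficiently small. Let $Y$ be the special fibre over $\overline{\mathbb F}_p$ of the canonical integral model [Ki1].

Cohomology, cycles and Chow groups have coefficients in $\Lambda=\overline{\mathbb Q}_\ell$, with $\ell\ne p$. We fix $\sqrt p\in\Lambda$ and trivialize Tate twists. The letter $r$ always denotes a sufficiently divisible positive integer. We write $\mathrm{Fr}_r$ for the $\overline{\mathbb F}_p$-linear $p^r$-Frobenius of $Y$, and $F_r=\mathrm{Fr}_r^*$.

Fix a Borel pair $T\subset B\subset G_{\mathbb Q_p}$. Let $\sigma$ be the arithmetic Frobenius, $W$ the Weyl group, $W_0=W^\sigma$, $Q^\vee$ the coroot lattice and $\rho$ the half sum of the positive roots. Put $\lambda^*=-w_0\lambda$. The dominant Hodge cocharacter $\mu$ satisfies $d=\langle2\rho,\mu\rangle$. The spherical Hecke algebras of $G^{\rm sc}(\mathbb Q_p)$ and $G(\mathbb Q_p)$ are
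$$\mathcal H=\Lambda[(Q^\vee)^\sigma]^{W_0}\ \subset\ J=\Lambda[X_*(T)^\sigma]^{W_0}.$$
They act on $H_c^*(Y)$ and $H^*(Y)$ by comparison with the complex fibre. The action is normalized in §3.2; the opposite convention replaces $e^\lambda$ by $e^{-\lambda}$.

For a rational cocharacter $\lambda$, let $\bar\lambda$ be its $\sigma$-average, and let $\lambda^\flat$ be the projection of $\bar\lambda$ to $Q^\vee\otimes\mathbb Q$ along the centre. Put
$$\Omega=\{\lambda^\flat:\lambda\in W\mu^*\}.$$
This finite set is $W_0$-stable. Let $\Omega^+$ be its set of dominant elements.

The Newton strata $Y_b$, for $b\in B(G,\mu^*)$, satisfy
$$\dim Y_b=\langle\rho,\mu+\nu_b\rangle-\tfrac12\operatorname{def}(b)\tag{1}$$
(Hamacher and C. Zhang for Hodge type; [SZ] in general). For $\nu\in\Omega^+$, let $Y_{\le\nu}$ be the closed union of the strata with $\nu_b^\flat\le\nu$. By (1), its codimension is at least the integer
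$$\delta(\nu)=d/2-\langle\rho,\nu\rangle .$$
For $\Sigma\subset\Omega^+$ put $Y_\Sigma=\bigcup_{\nu\in\Sigma}Y_{\le\nu}$.

The basic locus $Y_{\rm bas}$ is proper of dimension at most $d/2$. Equality holds exactly when $0\in\Omega$ [XZ, Proposition 4.2.10]. This is the condition $V_{\mu^*}^{\rm Tate}\neq0$ of [XZ], and in that case $Y_{\rm bas}=Y_{\le0}$. Let $\mathcal Z$ be the space of $d/2$-dimensional cycles on $Y_{\rm bas}$.

A maximal ideal $\mathfrak m\subset\mathcal H$ is a $W_0$-orbit of characters $s$ of $(Q^\vee)^\sigma$. Call $\mathfrak m$ **$i$-general** if
$$p^{r(d/2-i)}\,e^{r\nu}(s)\ \text{ is not a root of unity for any }0\ne\nu\in\Omega .$$
For $i=d/2$ we say **strongly general**. For eigensystems occurring in cohomology, this is the condition of [XZ, Definition 1.4.2]. A tempered $\mathfrak m$ is $i$-general for every $i\neq d/2$.

Finally, let $T^i_c\subset H_c^{2i}(Y)$ and $T^i\subset H^{2i}(Y)$ be the sums of the *generalized* eigenspaces of $F_r$ whose eigenvalue is $p^{ri}$ times a root of unity. They contain the Tate classes.

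### 1.2 Previous results

Xiao and Zhu [XZ, Theorem 1.1.4] generalized work of Tian–Xiao [TX] and Helm–Tian–Xiao [HTX]. They assume that $(G,X)$ is of Hodge type, that $Z_G$ is connected and that $0\in\Omega$. They prove:

* **(XZ1)** $\mathcal Z\cong C(G'(\mathbb Q)\backslash G'(\mathbb A_f)/K)\otimes V_{\mu^*}^{\rm Tate}$ as Hecke modules, for an inner form $G'$ that is compact modulo centre at infinity.
* **(XZ2)** The cycle class map $\mathcal Z\to H_c^d(Y)$ is injective on the isotypic components whose Satake parameter lies off an explicit divisor.
* **(XZ3)** For strongly general parameters, it surjects onto the Tate classes in two cases. Either the variety is one of Kottwitz's simple Shimura varieties, or $G^{\rm der}$ is simply connected and anisotropic and the representation is an unramified twist of Steinberg at another prime.

They prove (XZ3) by a dimension count, comparing two trace formulas. In [XZ, Remark 1.1.5(3)] they conjecture that it holds for general Shimura varieties.

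Van den Hove [vdH] recently extended the theorem to certain ramified PEL data. His surjectivity statement is again restricted to compact unitary varieties without endoscopy. These are the most general results on this question that I know of.

The Eichler–Shimura relation on cohomology is known for Hodge type by Wu [Wu], following [XZ2], and for abelian type by Daniels–van Hoften–Kim–Zhang [DHKZ]. Lee [Le] factored the Hecke polynomial according to unramified Newton strata. She proved the relation stratum by stratum for Hilbert modular varieties at inert primes, and under a Hodge–Newton decomposability hypothesis. Hamann and Lee [HL, §6.1] describe the basic contribution to generic torsion cohomology for certain PEL data.

### 1.3 New results

**Theorem 1 (Tate classes).** *Let $(G,X)$ be of abelian type, let $i$ be an integer, and let $\mathfrak m$ be $i$-general.*

1. *If $2i\ne d$, then $T^i_{c,\mathfrak m}=T^i_{\mathfrak m}=0$.*
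2. *If $2i=d$, every element of $T^i_{c,\mathfrak m}$ or $T^i_{\mathfrak m}$ is a linear combination of classes of $d/2$-dimensional irreducible components of $Y_{\rm bas}$. In particular, Frobenius is semisimple on these spaces. The map $T^i_{c,\mathfrak m}\to T^i_{\mathfrak m}$ is bijective.*
3. *If $2i=d$ and the integral model is proper, then $T^j_{\mathfrak m}$ consists of algebraic classes for every $j\ge d/2$.*

Part 2 proves the conjecture of Xiao and Zhu for abelian type. It assumes nothing about compactness, endoscopy, the centre, or the representation at other primes. For example, it applies to the noncompact varieties for $\mathrm{GU}(a,b)$ at inert primes, with $ab$ even.

Theorem 1 follows from a relation with no genericity hypothesis. For $\nu\in\Omega^+$ put
$$P_\nu(t)=\prod_{\nu'\in W_0\nu}\bigl(t-p^{rd/2}e^{r\nu'}\bigr)\in\mathcal H[t],\qquad P^\Sigma=\prod_{\nu\in\Omega^+\setminus\Sigma}P_\nu .$$

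**Theorem 2 (congruence relation with supports).** *Let $(G,X)$ be of abelian type and let $\Sigma\subset\Omega^+$. There are $N\ge1$ and a $d$-dimensional cycle $C$ on $Y\times Y$, whose support lies in $Y_\Sigma\times Y_\Sigma$ and is proper over both factors, such that*
$$P^\Sigma(F_r)^N=C_*\quad\text{on }H_c^*(Y).$$

For $\Sigma=\emptyset$ this is a weak form of the Eichler–Shimura relation. The case $\Sigma=\{0\}$ gives Theorem 1. The other cases locate the rest of the cohomology, also when $V_{\mu^*}^{\rm Tate}=0$.

**Corollary 3 (coniveau).** *Let $\mathfrak m\subset\mathcal H$ be any maximal ideal.*

1. *For $\alpha\in\Lambda$, put $\Sigma(\alpha)=\{\nu\in\Omega^+:P_\nu(\alpha)\in\mathfrak m\}$. The generalized $\alpha$-eigenspace of $F_r$ on $H^*(Y)_{\mathfrak m}$ restricts to zero on $Y\setminus Y_{\Sigma(\alpha)}$.*
2. *Suppose that, for each $\nu\in\Omega^+$, no root of $P_\nu\bmod\mathfrak m$ is $p^{r(\delta(\nu)+1)}$ times an algebraic integer. If $\alpha$ is $p^{rc}$ times an algebraic integer, with $c\in\mathbb Z_{\ge0}$, then this eigenspace is supported on a closed union of Newton strata of codimension at least $c$.*

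For proper $Y$, part 2 gives Grothendieck's generalized Tate conjecture [Gr, §10] for $H^*(Y)_{\mathfrak m}$. Its hypothesis is an ordinarity condition. It holds, for example, if every root of every $P_\nu\bmod\mathfrak m$ is algebraic and has valuation $r\delta(\nu)$ at some place above $p$.

In the setting of [XZ] we also determine the localized Chow groups and higher Chow groups.

**Theorem 4 (Chow groups).** *Let $(G,X)$ be of Hodge type with $Z_G$ connected. Then $J$ acts on $\mathcal Z$ and on $\mathrm{CH}^i(Y,j)$ by algebraic correspondences that induce the usual Hecke operators on $H_c^*(Y)$. Let $\mathfrak n\subset J$ be a maximal ideal such that $H_c^*(Y)_{\mathfrak n}\ne0$ and $\mathfrak n\cap\mathcal H$ is $i$-general.*

1. *$\mathrm{CH}^i(Y,j)_{\mathfrak n}=0$ unless $(2i,j)=(d,0)$.*
2. *If $2i=d$, both maps $\ \mathrm{CH}^{i}(Y)_{\mathfrak n}\leftarrow\mathcal Z_{\mathfrak n}\to T^{i}_{c,\mathfrak n}\ $ are isomorphisms.*

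Thus, for proper $Y$, the conjectures of Tate, of Beilinson (injectivity of the cycle class map) and of Parshin (vanishing of rational higher $K$-groups) hold in all degrees after localization at a tempered, strongly general $\mathfrak n$.

I do not treat $p=2$, data outside abelian type, or the algebraicity of the extra Tate classes at special parameters. Some hypothesis on $\mathfrak m$ is necessary in Theorem 1(2). On the square of a Shimura curve over $\mathbb Q$ the basic locus is finite, but the diagonal is a nonzero Tate class.

### 1.4 Method

No trace formula is used. Xiao and Zhu construct an action on $H_c^*(Y)$ of the endomorphism algebra of a vector bundle on $[\hat G\sigma/\hat G]$. We show that a power of the element corresponding to $P^\Sigma(F_r)$ factors through bundles with small highest weights. Mazur's inequality then bounds the support of the associated correspondence.

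The main inputs are the functor of [XZ] and Wu's theorem $S=T$. The passage from cohomological correspondences to cycles follows the idea of [dCM], and the dimension count it needs also appears in [Le]. The deduction of Theorem 4 follows ideas of Soulé [So] and Bloch–Srinivas [BS].

## 2. An identity on the dual group

In §§2–3 we assume that $Z_G$ is connected, so $\hat G_{\rm der}$ is simply connected. We regard $\hat G\sigma$ as a coset in $\hat G\rtimes\langle\sigma\rangle$, where $\sigma$ has finite order dividing $r$.

For representations $U,U'$ of $\hat G$, let $\operatorname{Hom}(\tilde U,\tilde U')$ be the space of morphisms $f:\hat G\sigma\to\operatorname{Hom}(U,U')$ satisfying $f(gxg^{-1})=gf(x)g^{-1}$. Restriction to $\hat T\sigma$ identifies $\mathcal O(\hat G\sigma)^{\hat G}$ with $J$, where $e^\lambda(t\sigma)=\lambda(t)$. Every maximal ideal of $J$ comes from a point of $\hat T\sigma$.

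Let $V_\lambda$ denote the irreducible representation of highest weight $\lambda$. Put $V=V_\mu$ and $R=\operatorname{End}(\tilde V)$. By Hilbert's finiteness theorem, $R$ is a finite $J$-module. Define $\varphi\in R$ by
$$\varphi(x)=x^{-r}|_V .$$

Let $z$ be the central component of $\overline{\mu^*}$. Each weight $\xi$ of $V$ satisfies $\bar\xi=-(\nu+z)$ with $\nu=-\xi^\flat\in\Omega$. For $x=t\sigma\in\hat T\sigma$ we have $x^r=t\,\sigma(t)\cdots\sigma^{r-1}(t)$. Hence
$$\varphi(x)\text{ acts on }V(\xi)\text{ by }e^{r(\nu+z)}(x).\tag{2}$$

For $\Sigma\subset\Omega^+$ put
$$u_\Sigma=\prod_{\nu\in\Omega\setminus W_0\Sigma}\bigl(\varphi-e^{r(\nu+z)}\bigr)\in R .$$
The index set is $W_0$-stable, so this is a polynomial in $\varphi$ with coefficients in $J$. Let $I_\Sigma\subset R$ be the span of all composites
$$\tilde V\to\tilde V_\lambda\to\tilde V\qquad\text{with }\lambda\text{ dominant and }(\lambda^*)^\flat\in\Sigma .$$
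It is a two-sided ideal.

**Proposition 5.** *Some power of $u_\Sigma$ lies in $I_\Sigma$.*

We first treat a single point of $\hat T\sigma$. Its centralizer need not be abelian or connected.

**Lemma 6.** *Let $x\in\hat T\sigma$ and let $Z$ be its centralizer in $\hat G$. Then $Z$ is reductive. For every irreducible $Z$-subrepresentation $E\subset V$, there is $\nu\in\Omega$ such that:*

* *(a) $\varphi(x)$ acts on $E$ by $e^{r(\nu+z)}(x)$;*
* *(b) $E$ is a $Z$-direct summand of some $V_\lambda$ with $(\lambda^*)^\flat\in W_0\nu$.*

*Proof.* The element $x$ is semisimple, since $x^r\in\hat T$. By Steinberg's theorem [St, §8], $Z'=Z\cap\hat G_{\rm der}$ is connected and reductive. The quotient $Z/Z'$ embeds in the torus $\hat G/\hat G_{\rm der}$, so $Z$ is reductive.

Put $A=(\hat T\cap\hat G_{\rm der})^\sigma$. The fundamental weights form a basis of $X^*(\hat T\cap\hat G_{\rm der})$, and $\sigma$ permutes them. Therefore $A$ is a torus, and we may identify the restriction $\lambda|_A$ of a weight with $\lambda^\flat$. It also follows that every dominant element of $X^*(A)$ is $\lambda^\flat$ for a dominant weight $\lambda$ of $\hat T$.

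The torus $A$ contains the image of the regular cocharacter $2\rho$. Its centralizer in $Z'$ is therefore $\hat T\cap Z'=A$. So $A$ is a maximal torus of $Z'$.

Choose an irreducible $Z'$-subrepresentation $E'\subset E$ and an extremal $A$-weight $\chi$ of $E'$. Put $\nu=-\chi\in\Omega$. The element $x^r$ is central in $Z$, so it acts on $E$ by a scalar. Evaluating on a vector of weight $\chi$ and using (2) gives (a).

Next choose a dominant $\lambda$ with $\lambda^\flat\in W_0\chi$. Then $\chi$ is an $A$-weight of $V_\lambda$, and $(\lambda^*)^\flat\in W_0\nu$. Fix a $W$-invariant inner product. The set of $A$-weights of $V_\lambda$ is $W_0$-stable. A dominant member $\chi'$ of it satisfies $\chi'\le\lambda^\flat$, so
$$|\lambda^\flat|^2-|\chi'|^2=(\lambda^\flat-\chi',\lambda^\flat+\chi')\ge0 .$$
Thus $\chi$ has maximal length among these weights, and is a vertex of their convex hull. It is therefore an extremal weight of any irreducible $Z'$-constituent of $V_\lambda$ in which it occurs. Such a constituent is isomorphic to $E'$. Hence $\operatorname{Hom}_{Z'}(E,V_\lambda)\ne0$.

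The diagonalizable group $Z/Z'$ has an eigenvector in this space, and its eigencharacter extends to a character $\psi$ of $\hat G/\hat G_{\rm der}$. Then $E$ embeds $Z$-equivariantly in $V_\lambda\otimes\psi^{-1}$. This twist does not change $\lambda^\flat$, and (b) follows because $Z$ is reductive. ∎

*Proof of Proposition 5.* Write $u=u_\Sigma$, $I=I_\Sigma$ and $n=\dim V$. Let $\mathfrak n\subset J$ be a maximal ideal, coming from $x\in\hat T\sigma$ with centralizer $Z$.

*Step 1: there is $v\in I$ with $v(x)=u(x)$.* The orbit of the semisimple element $x$ is closed [Bo, Theorem 9.2]. Restriction of functions to this orbit is surjective, and taking $\hat G$-invariants is exact. So evaluation at $x$,
$$\operatorname{Hom}(\tilde U,\tilde U')\to\operatorname{Hom}_Z(U,U'),\tag{3}$$
is surjective for all $U,U'$.

Decompose $V=\bigoplus E_k$ into irreducible $Z$-representations, and choose $\nu_k$ for $E_k$ as in Lemma 6. By (a), $u(x)$ acts on $E_k$ by a scalar, and this scalar is zero unless $\nu_k\in W_0\Sigma$. If $\nu_k\in W_0\Sigma$, then by (b) the projector onto $E_k$ factors $Z$-equivariantly through some $V_\lambda$ with $(\lambda^*)^\flat\in\Sigma$. Lifting the two factors by (3) and summing over $k$ gives $v$.

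*Step 2: $u^n\in I+\mathfrak nR$.* The non-leading coefficients of the characteristic polynomial of $u-v$ lie in $J$ and vanish at $x$. By Cayley–Hamilton, $(u-v)^n\in\mathfrak nR$. This proves the claim, since $I$ is a two-sided ideal.

*Step 3.* Put $\bar R=R/I$, which we may assume is nonzero, and let $D$ be the image of $J[u]$ in $\bar R$. Then $D$ is commutative and finite over $J$, and $\bar R$ is a finite faithful $D$-module. Let $\mathfrak p$ be a maximal ideal of $D$, lying over the maximal ideal $\mathfrak n$ of $J$. By Nakayama's lemma, $\bar R/\mathfrak p\bar R\ne0$. By Step 2, $u^n$ kills this $D/\mathfrak p$-vector space, so $u\in\mathfrak p$.

Thus $u$ lies in every maximal ideal of the finitely generated $\Lambda$-algebra $D$. It is therefore nilpotent in $D$. ∎

## 3. From the dual group to algebraic cycles

In this section $(G,X)$ is of Hodge type and $Z_G$ is connected.

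### 3.1 Cycles as correspondences

Let $\Gamma\subset Y\times Y$ be closed, of dimension at most $d$, and proper over both factors. Since $Y$ is smooth, the space of cohomological correspondences of the constant sheaf supported on $\Gamma$ is
$$\operatorname{Hom}_\Gamma(p_1^*\Lambda,p_2^!\Lambda)=H^{2d}_\Gamma(Y\times Y)=Z_d(\Gamma)=\mathrm{CH}_d(\Gamma).\tag{4}$$
A cycle $C\in Z_d(\Gamma)$ acts by $C_*\alpha=p_{2*}(p_1^*\alpha\cdot C)$ on $H_c^*(Y)$, on $H^*(Y)$ and on $\mathrm{CH}^i(Y,j)$.

Suppose that $\Gamma'$ and the set-theoretic composite $\Gamma'\circ\Gamma$ are of the same kind. The refined intersection product [Fu, Chapters 8 and 16] gives a well-defined cycle
$$C'\circ C=p_{13*}(p_{12}^*C\cdot p_{23}^*C')\in Z_d(\Gamma'\circ\Gamma),$$
which acts by $C'_*C_*$. Composition of cohomological correspondences is given by the same formula in cohomology with supports (compare [CH, §2]). Cycle classes with supports respect pullbacks, products and proper pushforwards. So (4) respects composition.

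### 3.2 The results we use

Let $\mathrm{Sht}_\lambda$ be the stack of local shtukas $\mathcal E\dashrightarrow{}^\sigma\mathcal E$ bounded by $\lambda$. Let $\mathrm{Sht}^\eta_{\lambda|\lambda'}$ classify quasi-isogenies bounded by $\eta$ between points of $\mathrm{Sht}_\lambda$ and $\mathrm{Sht}_{\lambda'}$. Sheaves and correspondences live on truncations of these stacks. We suppress the truncations, since pullback to $Y$ does not depend on them [XZ, §7.3.11]. We also suppress perfections, which change neither closed subsets nor étale sheaves.

**(I)** [XZ, Theorem 6.0.1 and §5.4]. There is a $\Lambda$-linear functor $S$ with the following properties.

* It sends $\tilde V_\lambda$ to the pullback of the Satake sheaf $\operatorname{Sat}(V_\lambda)$ to $\mathrm{Sht}_\lambda$.
* It sends a morphism $\tilde V_\lambda\to\tilde V_{\lambda'}$ to a finite sum of cohomological correspondences on stacks $\mathrm{Sht}^\eta_{\lambda|\lambda'}$.
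* Morphisms in the target are composed by composing correspondences and then pushing forward along the proper map
$$\mathrm{Comp}:\mathrm{Sht}^\eta_{\lambda|\lambda'}\times_{\mathrm{Sht}_{\lambda'}}\mathrm{Sht}^{\eta'}_{\lambda'|\lambda''}\to\mathrm{Sht}^{\eta+\eta'}_{\lambda|\lambda''}.$$

**(II)** [XZ, Propositions 7.2.4 and 7.3.6, §7.3.11]. There is a map $Y\to\mathrm{Sht}_\mu$, smooth after truncation, under which $S(\tilde V)$ pulls back to $\Lambda[d](d/2)$. The base changes of $\mathrm{Sht}^\eta_{\mu|\mu}$ to $Y$ along its two projections are the same scheme $Y^\eta$, which is proper over both copies of $Y$. Correspondences pull back to $Y^\eta$, and pullback commutes with composition and with pushforward along $\mathrm{Comp}$. These compatibilities hold for the correspondences themselves, before passing to cohomology: see the proof of [XZ, Lemma 7.3.12], and [XZ, Proposition 5.3.23 and §A.2].

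**(III)** [Wu, Theorem 1.1]. The resulting action of $f\in J\subset R$ on $H_c^*(Y)$ is the Hecke operator $f$. Wu states this for characters of representations of ${}^LG$, whose restrictions to $\hat G\sigma$ span $J$. This identity fixes our convention for the Hecke action.

### 3.3 The homomorphism to cycles

**Proposition 7.** *There is a $\Lambda$-algebra homomorphism $\operatorname{cyc}$ from $R$ to a composition algebra of $d$-cycles on $Y\times Y$. The supports of these cycles are proper over both factors and lie in $\bigcup_bY_b\times Y_b$. Moreover:*

* *(a) for $f\in J$, the cycle $\operatorname{cyc}(f)$ acts on $H_c^*(Y)$ as the Hecke operator $f$;*
* *(b) $\operatorname{cyc}(\varphi)=p^{-rd/2}\Phi$, where $\Phi$ is the reduced cycle $\{(\mathrm{Fr}_r\,y,\,y)\}$, which acts by $\mathrm{Fr}_r^*$;*
* *(c) for $v\in I_\Sigma$, the cycle $\operatorname{cyc}(v)$ is supported on $Y_\Sigma\times Y_\Sigma$.*

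*Proof.* The fibre of $Y^\eta\to Y$ over a closed point of $Y_b$ is closed in the affine Deligne–Lusztig variety $X_{\mu^*}(b)$ [XZ, §5.2.11]. By [Zh, Theorem 3.1], that variety has dimension $\langle\rho,\mu-\nu_b\rangle-\frac12\operatorname{def}(b)$. Adding (1), we get
$$\dim Y^\eta\le\max_b\bigl(d-\operatorname{def}(b)\bigr)\le d .$$
So the image $\Gamma_\eta\subset Y\times Y$ of $Y^\eta$ is as in §3.1. It lies in $\bigcup_b Y_b\times Y_b$, and $\Gamma_{\eta'}\circ\Gamma_\eta\subset\Gamma_{\eta+\eta'}$.

For $v\in R$, pull $S(v)$ back to the schemes $Y^\eta$, push it forward to the $\Gamma_\eta$, and apply (4). Call the resulting cycle $\operatorname{cyc}(v)$. By (I), (II) and §3.1, $\operatorname{cyc}$ is an algebra homomorphism. Statement (a) is (III).

*Proof of (b).* On cohomology, this is the known identification behind the deduction of the Eichler–Shimura relation in [XZ2] and [Wu]. We check it for correspondences.

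For a representation $U$, let $\sigma U$ be the same space with $g$ acting through $\sigma^{-1}(g)$. Define $t_U:\tilde U\to\widetilde{\sigma U}$ by $t_U(g\sigma)=\sigma^{-1}(g)|_U$. Multiplying out gives
$$\varphi=t_V^{-1}\circ t_{\sigma V}^{-1}\circ\dots\circ t_{\sigma^{r-1}V}^{-1}.\tag{5}$$

In the notation of [XZ, §6.2.1], $t_U^{-1}=\Xi_{U^*}(\mathrm{ev}\otimes\mathrm{id}_U)$, where $\mathrm{ev}:\sigma U^*\otimes\sigma U\to\mathbf 1$ is the evaluation. By [XZ, Construction 6.2.2], $S(t_U^{-1})$ is therefore the composite of the three correspondences attached to
$$\sigma U\xrightarrow{\ \mathrm{coev}\otimes\mathrm{id}\ }\sigma U\boxtimes(\sigma U^*\otimes\sigma U)\longrightarrow(\sigma U^*\otimes\sigma U)\boxtimes U\xrightarrow{\ \mathrm{ev}\otimes\mathrm{id}\ }U ,$$
where the middle arrow is the inverse partial Frobenius. By [XZ, Lemma 6.1.13], the evaluation can be moved in front of the partial Frobenius. It then cancels the coevaluation, by [XZ, Lemma 6.1.8] and the identity $(\mathrm{id}\otimes\mathrm{ev})(\mathrm{coev}\otimes\mathrm{id})=\mathrm{id}$.

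What remains is the partial Frobenius correspondence for a single modification. It is supported on the locus where the left shtuka is the Frobenius twist of the right one, the two being related by the structure map $\mathcal E\dashrightarrow{}^\sigma\mathcal E$. On sheaves it is the isomorphism $\sigma^*\operatorname{Sat}(\sigma U)\cong\operatorname{Sat}(U)$ [XZ, Lemma 6.1.11], normalized by $\sqrt p$ as in [XZ, §3.4].

Now compose $r$ of these, as in (5), and pull back to $Y$. The quasi-isogeny becomes the relative Frobenius $\mathcal A_y\to\mathcal A_y^{(p^r)}$ of the abelian variety at $y$. It carries the tensors and the level structure to their Frobenius twists. These data determine the point of $Y$ [Ki2, Corollary 1.3.11], so the left point is $\mathrm{Fr}_r\,y$. The map on sheaves is the Frobenius structure of $\Lambda[d](d/2)$, which is $p^{-rd/2}$ times that of $\Lambda[d]$. Under (4) this is $p^{-rd/2}\Phi$.

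*Proof of (c).* We may assume $v=v_2v_1$, with $v_1:\tilde V\to\tilde V_\lambda$, $v_2:\tilde V_\lambda\to\tilde V$ and $(\lambda^*)^\flat\in\Sigma$. By (I), $S(v)$ is a sum of pushforwards along maps
$$\mathrm{Comp}:\mathrm{Sht}^\eta_{\mu|\lambda}\times_{\mathrm{Sht}_\lambda}\mathrm{Sht}^{\eta'}_{\lambda|\mu}\to\mathrm{Sht}^{\eta+\eta'}_{\mu|\mu}.$$
By (II), $\operatorname{cyc}(v)$ is supported on the images in $Y\times Y$ of the base changes of these proper maps.

At a point $(y,y')$ of such an image, the shtukas of $y$ and $y'$ are quasi-isogenous to a shtuka bounded by $\lambda$. By Mazur's inequality ([RR, Theorem 4.2]; see [XZ, §5.2.10]), their common Newton point is at most $\overline{\lambda^*}$. So $y,y'\in Y_\Sigma$. ∎

Part (c) does not require a Shimura variety attached to $\lambda$, and $\lambda$ need not be minuscule.

## 4. Proof of Theorem 2

### 4.1 Hodge type with connected centre

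Put
$$\tilde P^\Sigma(t)=\prod_{\nu\in\Omega\setminus W_0\Sigma}\bigl(t-p^{rd/2}e^{r(\nu+z)}\bigr)\in J[t].$$
Then $\tilde P^\Sigma(p^{rd/2}\varphi)$ is a scalar multiple of $u_\Sigma$. Propositions 5 and 7 give an identity of cycles
$$\tilde P^\Sigma(\Phi)^N=C,\qquad\operatorname{supp}C\subset Y_\Sigma\times Y_\Sigma,\tag{6}$$
in which the coefficients of $\tilde P^\Sigma$ are interpreted through $\operatorname{cyc}$. The integer $N$ does not depend on $K^p$.

The element $e^{rz}\in J$ is the Hecke operator of the central element $(rz)(p)$. The group $Z_G(\mathbb Q)\backslash Z_G(\mathbb A_f)/(K\cap Z_G(\mathbb A_f))$ is finite. So $e^{rz}$ acts trivially on $H_c^*(Y)$ for $r$ sufficiently divisible. Hence $\tilde P^\Sigma(\Phi)$ acts on $H_c^*(Y)$ as $P^\Sigma(F_r)$, and (6) proves Theorem 2 in this case.

### 4.2 An auxiliary datum

Now let $(G,X)$ be of abelian type. By [Ki1, Lemma 3.4.13], there is a Hodge type datum $(G_0,X_0)$, unramified at $p$, with a central isogeny $G_0^{\rm der}\to G^{\rm der}$ that identifies the adjoint data. We make its centre connected by a standard enlargement.

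Choose a Hodge embedding $G_0\subset\mathrm{GSp}(M,\psi)$ and an imaginary quadratic field $E$ unramified at $p$. Give $M\otimes E$ the symplectic form $\psi\otimes\operatorname{tr}_{E/\mathbb Q}(a\bar b)$. Let $L_0$ be the centre of the semisimple subalgebra of $\operatorname{End}(M)$ generated by $G_0(\mathbb Q)$, and put $L=L_0\otimes E$.

The Galois set $\operatorname{Hom}(L_0,\overline{\mathbb Q})$ is the set of highest weights of $M$, so $L$ is unramified at $p$. The adjoint involution preserves $L$. It is positive on $L$, because $L$ commutes with the complex structures in $X_0$. It is nontrivial on $E$, so $L$ is a product of CM fields. Consequently
$$T_1=\{a\in L^\times:a\bar a\in\mathbb G_m\}$$
is a torus, unramified at $p$, which centralizes $G_0$ and contains its centre.

The group $G_1=G_0T_1\subset\mathrm{GSp}(M\otimes E)$ has centre $T_1$ and derived group $G_0^{\rm der}$. It defines a Hodge type datum $(G_1,X_1)$, unramified at $p$. By real approximation, we may arrange that $X$ and $X_1$ share a component $X^+$. Let $K_{1,p}$ be the hyperspecial subgroup attached to the same vertex of the reduced building as $K_p$.

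### 4.3 Descent

The group $G(\mathbb A_f^p)$ permutes the geometric components of the tower transitively [Ki1, Lemma 2.2.5]. It respects Frobenius, the action of $\mathcal H$ and the Newton strata. So it suffices to treat, for every $K^p$, the component $Y^0$ corresponding to $X^+\times\{1\}$.

Take $K_1^p$ small, and let $Y_1^0$ be the corresponding component for $G_1$. The construction of the integral models [Ki1, §3.4] gives a finite étale map between these components of the models, over a finite unramified extension of $\mathbb Z_p$. On complex points it is induced by the identity of $X^+$. Let $\pi:Y_1^0\to Y^0$ be its special fibre. It commutes with $\mathrm{Fr}_r$ and preserves the adjoint Newton points $\nu_b^\flat$ [SZ, §2].

For $G_1$, the cohomology of the special fibre agrees with that of the complex fibre, with or without supports. This follows from the existence of smooth toroidal compactifications [Ma]. Since $\pi_*\pi^*=\deg\pi$, the same holds for $G$.

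We claim that $\pi^*$ is $\mathcal H$-linear. Choose a compact open subgroup $K^{\rm sc}\subset G^{\rm sc}(\mathbb A_f)$ that is hyperspecial at $p$ and maps into both $K$ and $K_1$. By strong approximation,
$$\mathcal X=G^{\rm sc}(\mathbb Q)\backslash X^+\times G^{\rm sc}(\mathbb A_f)/K^{\rm sc}$$
is connected. It is a finite cover of both complex components, compatibly with $\pi$. For $\lambda\in(Q^\vee)^\sigma$, the map
$$K_p^{\rm sc}\lambda(p)K_p^{\rm sc}/K_p^{\rm sc}\to K_p\lambda(p)K_p/K_p$$
is bijective, because $K_p$ is the product of $T(\mathbb Z_p)$ and the image of $K_p^{\rm sc}$. The same holds for $G_1$. So $\mathcal H$ preserves both components, and both pullbacks to $H_c^*(\mathcal X)$ are $\mathcal H$-linear. These pullbacks are injective, which proves the claim.

Let $C_1$ be the cycle of §4.1 for $G_1$, restricted to $Y_1^0\times Y_1^0$. On $H_c^*(Y^0)$ we have
$$P^\Sigma(F_r)^N=\frac1{\deg\pi}\,\pi_*\,P^\Sigma(F_r)^N\,\pi^*=\frac1{\deg\pi}\bigl((\pi\times\pi)_*C_1\bigr)_* .$$
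The last cycle is supported on $Y_\Sigma\times Y_\Sigma$, and its support is proper over both factors. Summing over the components of $Y$ proves Theorem 2. ∎

### 4.4 Cohomology without supports

Under Poincaré duality, $F_r$ is adjoint to $p^{rd}F_r^{-1}$. A Hecke operator $f$ is adjoint to $f^\vee$, where $(e^\lambda)^\vee=e^{-\lambda}$. We have
$$p^{rd}F_r^{-1}-p^{rd/2}e^{-r\nu}=-p^{rd/2}e^{-r\nu}F_r^{-1}\bigl(F_r-p^{rd/2}e^{r\nu}\bigr).$$
So the adjoint of $P^\Sigma(F_r)$ is $P^\Sigma(F_r)$ times a commuting invertible operator. The adjoint of $C_*$ is induced by the transposed cycle ${}^tC$. Hence
$$P^\Sigma(F_r)^N\,H^*(Y)=({}^tC)_*\,H^*(Y).\tag{7}$$

## 5. Applications

### Proof of Corollary 3

Put $\Sigma=\Sigma(\alpha)$. On the generalized $\alpha$-eigenspace in $H^*(Y)_{\mathfrak m}$, the only eigenvalue of $P^\Sigma(F_r)$ is $P^\Sigma(\alpha)\bmod\mathfrak m$, which is nonzero. By (7), this eigenspace lies in the image of $({}^tC)_*$. That operator factors through $H^*_{Y_\Sigma}(Y)$, which proves part 1.

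Under the hypotheses of part 2, every $\nu\in\Sigma(\alpha)$ has $\delta(\nu)\ge c$. So $Y_{\Sigma(\alpha)}$ has codimension at least $c$. ∎

### Proof of Theorem 1

Take $\Sigma=\{0\}\cap\Omega^+$ and write $P=P^\Sigma$. The cycle $C$ of Theorem 2 has dimension $d$ and lies on $Y_{\rm bas}\times Y_{\rm bas}$, while $\dim Y_{\rm bas}\le d/2$. Therefore
$$C=\sum_{a,b}c_{ab}\,[Z_a\times Z_b],\tag{8}$$
where the $Z_a$ are the $d/2$-dimensional components of $Y_{\rm bas}$. The cycle $Z_a\times Z_b$ acts by
$$\alpha\mapsto\Bigl(\int_{Z_a}\alpha\Bigr)\operatorname{cl}(Z_b).$$
So $C_*$ and $({}^tC)_*$ vanish outside degree $d$, and in degree $d$ their images lie in $\operatorname{cl}(\mathcal Z)$.

On $T^i_{c,\mathfrak m}$ and $T^i_{\mathfrak m}$, the eigenvalues of $P(F_r)$ have the form
$$\prod_{0\ne\nu\in\Omega}\bigl(\zeta p^{ri}-p^{rd/2}e^{r\nu}(s)\bigr),\qquad\zeta\text{ a root of unity}.$$
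They are nonzero because $\mathfrak m$ is $i$-general. So both spaces lie in the image of $P(F_r)^N$. Theorem 2 and (7) now give part 1 and the first assertion of part 2. Semisimplicity follows, because $F_r$ acts on $\operatorname{cl}(\mathcal Z)$ by the scalar $p^{rd/2}$.

Let $2i=d$. The classes $\operatorname{cl}(Z_a)$ come from $H_c^d(Y)$, and the map $H_c^d(Y)\to H^d(Y)$ commutes with $\mathcal H$ and $F_r$. Hence $T^i_{c,\mathfrak m}\to T^i_{\mathfrak m}$ is surjective. Its Poincaré dual is the corresponding map for $\mathfrak m^\vee$, which is also strongly general. So it is injective as well.

For part 3, let $L$ be the class of the canonical bundle. This bundle is ample on the compact complex fibre. Cup product with $L$ commutes with the Hecke operators, since the Hecke correspondences are étale there. By hard Lefschetz,
$$L^{j-d/2}:H^d(Y)_{\mathfrak m}\to H^{2j}(Y)_{\mathfrak m}$$
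is surjective. It multiplies Frobenius eigenvalues by $p^{r(j-d/2)}$, so it maps $T^{d/2}_{\mathfrak m}$ onto $T^j_{\mathfrak m}$. Part 2 finishes the proof. ∎

### Proof of Theorem 4

Let $J$ act through $\operatorname{cyc}$. These correspondences preserve $Y_{\rm bas}$, so they also act on $\mathcal Z=\mathrm{CH}_{d/2}(Y_{\rm bas})$. The maps from $\mathcal Z$ to $\mathrm{CH}^{d/2}(Y)$ and to $H_c^d(Y)$ are $J$-linear.

Let $\alpha\in\mathrm{CH}^i(Y,j)$. Choose $r$ so divisible that $\alpha$ comes from the model of $Y$ over $\mathbb F_{p^r}$. Then $\mathrm{Fr}_r^*\alpha=p^{ri}\alpha$, because Frobenius acts on rational $K$-theory as the Adams operation $\psi^{p^r}$ (see [So]).

Apply the identity of cycles (6) to $\alpha$, with $\Sigma=\{0\}\cap\Omega^+$. By (8),
$$D\alpha=\sum_{a,b}c_{ab}\,(Z_a\times Z_b)_*\alpha,\qquad D=\tilde P^\Sigma(p^{ri})^N\in J .$$
Since $e^{rz}$ acts trivially on $H_c^*(Y)_{\mathfrak n}\ne0$, we have $e^{rz}\equiv1\pmod{\mathfrak n}$. As $\mathfrak n\cap\mathcal H$ is $i$-general, it follows that $D\notin\mathfrak n$.

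By the projection formula, $(Z_a\times Z_b)_*\alpha=\beta_a\cdot[Z_b]$. Here
$$\beta_a\in\mathrm{CH}^{i-d/2}(\operatorname{Spec}\overline{\mathbb F}_p,\,j)$$
is the pushforward of $\alpha\cdot[Z_a]$ from the proper variety $Z_a$. By Quillen's computation of the $K$-theory of finite fields, this group vanishes with $\Lambda$-coefficients unless $(2i,j)=(d,0)$. This proves part 1. For $(2i,j)=(d,0)$, it shows that $\mathcal Z_{\mathfrak n}\to\mathrm{CH}^i(Y)_{\mathfrak n}$ is surjective.

Now let $2i=d$. The map $\mathcal Z_{\mathfrak n}\to T^i_{c,\mathfrak n}$ is surjective by Theorem 1 and $J$-linearity. If $0\notin\Omega$, then $\mathcal Z=0$ and we are done.

Suppose $0\in\Omega$. In [XZ, §7.4], $\mathcal Z$ is written as a direct sum of spaces of functions on the Shimura set of $G'$. Each summand is embedded by the correspondence attached to a morphism $\tilde V_\tau\to\tilde V$, with $\tau$ central. These morphisms commute with $J$, so our action on $\mathcal Z$ is the Hecke action in (XZ1). That Hecke module is semisimple.

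Therefore (XZ2) says that $\mathcal Z_{\mathfrak n}\to H_c^d(Y)$ is injective if $\mathfrak n$ lies off the divisor of [XZ, Theorem 1.4.1]. At each point of that divisor, $e^{\beta}(s)=1$ for some relative coroot $\beta$ that has a nonzero rational multiple in $\Omega$. A strongly general parameter thus lies off the divisor, and $\mathcal Z_{\mathfrak n}\to T^i_{c,\mathfrak n}$ is bijective.

Finally, regard $\mathcal Z_{\mathfrak n}$ as a direct summand of the finite-dimensional space $\mathcal Z$. By the injectivity just proved and Theorem 1(2), the composite
$$\mathcal Z_{\mathfrak n}\to\mathrm{CH}^i(Y)\to H^d(Y)$$
is injective. So the first map is injective, and it remains so after localization at $\mathfrak n$. ∎
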